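# Large-data wave operators and small-data scattering for the Gross–Pitaevskii equation in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gustafson, Nakanishi and Tsai constructed dispersive solutions of the two-dimensional Gross–Pitaevskii equation from small, spatially localized final states. We remove the smallness assumption and replace the localization by one angular derivative. In the same space we prove asymptotic completeness for small initial data. In particular, every sufficiently small Schwartz perturbation of the constant state scatters.

## 1. Introduction

We study
$$i\partial_t\psi=-\Delta\psi+(|\psi|^2-1)\psi,\qquad \psi=1+u:\mathbb R\times\mathbb R^2\to\mathbb C. \tag{GP}$$
By Gérard [4], every datum with $\nabla\psi,\ |\psi|^2-1\in L^2$ gives a unique global solution continuous in the energy space. "Solution" always means such a solution.

Write $f=f_R+if_I$, and set
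$$G=(2-\Delta)^{-1},\quad U=\sqrt{-\Delta G},\quad H=\sqrt{-\Delta(2-\Delta)},\quad Vf=Uf_R+if_I .$$
The linearized equation has the solutions $Ve^{-itH}\varphi$. We use the normal form of [7],
$$z=Z(u)=V^{-1}(u+G|u|^2).$$

### Previous results

In dimensions $d\ge4$, small-data scattering was proved by Gustafson, Nakanishi and Tsai [6]. For $d=3$ they proved scattering for small weighted data, and existence of a solution for every finite-energy final state [8]. Guo, Hani and Nakanishi [5] replaced the weights by angular regularity for $d=3$.

For $d=2$, the best result I know is [7, Theorem 1.2]. It assumes that
$$\varphi\in H^1,\qquad \langle\xi\rangle^{-1/2}|\xi|^{|k|}\partial^k\hat\varphi\in L^2\cap L^\infty\quad(|k|\le2), \tag{1.1}$$
and that $\|\varphi\|_{\dot B^1_{1,1}}$ is **small**. It gives a solution with $\|Z(u(t))-e^{-itH}\varphi\|_{\dot H^1}\lesssim t^{-1+\varepsilon}$.

That paper leaves open whether small localized *initial* data disperse in the plane. I know of no such result, even for radial Schwartz data. Small energy alone is not enough, because there are travelling waves of arbitrarily small energy [1].

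### New results

Fix $0<\sigma<1/4$, and let $\Omega=x_1\partial_2-x_2\partial_1$. Define $\mathcal H\subset\dot H^\sigma\cap\dot H^1$ by
$$\|f\|_{\mathcal H}^2=\|U^\sigma f\|_{H^1}^2+\|U^\sigma\Omega f\|_2^2 .$$
This space contains every radial $H^1$ function. It also contains every $\varphi$ satisfying (1.1), since
$$\|\Omega\hat\varphi\|_2^2\le\|\langle\xi\rangle^{1/2}\hat\varphi\|_2\,\|\langle\xi\rangle^{-1/2}\Omega^2\hat\varphi\|_2 .$$

Let $\mathcal E=\{u\in L^3:\nabla u,\ u_R\in L^2\}$. The solution space $X(I)\subset C(I;\mathcal H)$ is defined in Section 2. We say that $1+u$ **scatters to** $\varphi$ if, for some $T$, we have $u\in C([T,\infty);\mathcal E)$, $Z(u)\in X([T,\infty))$, and
$$\|Z(u(t))-e^{-itH}\varphi\|_{\mathcal H}+\|u(t)\|_3\to0\qquad(t\to\infty).$$
In that case $\|u(t)\|_p\to0$ for $3\le p<\infty$, by interpolation with $\dot H^1$. Hence $G|u|^2\to0$ in $H^2$, and $u$ itself is asymptotically linear:
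$$\|\nabla(u-Ve^{-itH}\varphi)\|_2+\|(u-Ve^{-itH}\varphi)_R\|_2\to0 .$$

**Theorem 1 (final states of any size).** For every $\varphi\in\mathcal H$ there is exactly one solution of (GP) that scatters to $\varphi$.

**Theorem 2 (small initial data).** There is $\delta>0$ such that, if $\|Z(u_0)\|_{\mathcal H}+\|u_0\|_3\le\delta$, then the solution with $\psi(0)=1+u_0$ scatters to some $\varphi_\pm\in\mathcal H$ as $t\to\pm\infty$. The maps $Z(u_0)\mapsto\varphi_\pm$ are bi-Lipschitz homeomorphisms between neighbourhoods of $0$ in $\mathcal H$. The hypothesis holds whenever
$$\|u_0\|_{H^1}+\|\Omega u_0\|_2+\|\operatorname{Re}u_0\|_1+\|\Omega\operatorname{Re}u_0\|_1 \tag{1.2}$$
is sufficiently small.

**Theorem 3 (rates without smallness).** If $\varphi$ satisfies (1.1), then the solution of Theorem 1 obeys, for $0<\theta\le1$, $\varepsilon>0$ and large $t$,
$$\|Z(u(t))-e^{-itH}\varphi\|_{\dot H^\theta}\lesssim t^{-\theta+\varepsilon},\qquad \|u(t)\|_4\lesssim t^{-1/2+\varepsilon}.$$

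I do not claim that the restriction $\sigma<1/4$ or the angular derivative is optimal.

The main new tool is a global trilinear estimate, uniform in the angular modes (Proposition 7). Its resonant part decays as the modes grow, and this permits large final states.

The use of angular regularity in place of weights follows [5]. The variation spaces are those of Koch and Tataru, as presented in [9]. The nondegeneracy condition in Lemma 6 comes from Christ, Li, Tao and Thiele [3].

## 2. Spaces and linear estimates

The symbols satisfy $H'(r)\sim\langle r\rangle$ and $H''(r)\sim U(r)\sim\min(r,1)$. For $N\in2^{\mathbb Z}$, let $P_N$ be a smooth radial Littlewood–Paley projection to $N/2\le|\xi|\le2N$. From [7, Lemma 1.4] we use
$$\|e^{-itH}P_Nf\|_\infty\lesssim|t|^{-1}\|P_Nf\|_1,\qquad \|e^{-itH}f\|_{L^4_{t,x}}\lesssim\|f\|_2. \tag{2.1}$$

A function has *mode* $\ell$ if it has the form $f(r)e^{i\ell\theta}$. Let $\pi_\ell$ be the projection onto that mode. Radial multipliers preserve modes, and $\partial_\pm=\partial_1\pm i\partial_2$ shift them by $\pm1$. Call $\phi$ *elementary* if it has one mode and $\hat\phi\in C_c^\infty(\mathbb R^2\setminus0)$. Finite sums of elementary functions are dense in $\mathcal H$.

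For right-continuous $L^2$-valued functions on an interval $I$, put
$$\|g\|_{\mathcal V}=\sup_t\|g(t)\|_2+\sup_{t_0<\dots<t_m}\Big(\sum_k\|g(t_{k+1})-g(t_k)\|_2^2\Big)^{1/2},\qquad \|v\|_*=\|e^{itH}v\|_{\mathcal V}.$$
Define
$$\|z\|_Y^2=\sum_\ell\|\langle\nabla\rangle U^\sigma\pi_\ell z\|_*^2,\qquad 
\|z\|_X^2=\|z\|_Y^2+\sum_\ell\ell^2\|U^\sigma\pi_\ell z\|_*^2 .$$
The Banach space $X(I)$ consists of the $z\in C(I;\mathcal H)$ with $\|z\|_X<\infty$. We use four standard facts.

* **(V1)** For $p>2$, one can write $g=\sum c_ia_i$ with $\sum|c_i|\lesssim_p\|g\|_{\mathcal V}$. Here each $a_i=\sum_k1_{I_k}\phi_k$ is a step function with disjoint steps and $\sum_k\|\phi_k\|_2^p\le1$. This is the embedding $V^2\subset U^p$ of [9, Section 2].
* **(V2)** On $\mathbb R$, $\|g(\cdot+h)-g\|_{L^2_tL^2}\le|h|^{1/2}\|g\|_{\mathcal V}$. To see this, integrate the variation along $t+h\mathbb Z$ over one period.
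* **(V3)** If $\|g\|_{\mathcal V}<\infty$ on a right half-line, then $g(\infty)$ exists and $\|g-g(\infty)\|_{\mathcal V([T,\infty))}\to0$.
* **(V4)** Let $\mathcal DF(t)=\int_{t_0}^te^{-i(t-s)H}F(s)\,ds$. Duality in $\ell^2L^2$ gives $\|\mathcal DF\|_*\lesssim\sup|\iint F\bar v|$, over $v$ with bounded time support and $\|v\|_*\le1$. If this supremum is finite on $[T,\infty)$, then (V3) allows $t_0=\infty$.

Put $W=L^1_tL^2_x+L^{4/3}_{t,x}$. For functions $v_\ell$ of distinct modes, $\|\sum v_\ell\|_*^2\lesssim\sum\|v_\ell\|_*^2$. Thus (2.1), (V1) and (V4) give
$$\|v\|_{L^4_{t,x}}\lesssim\|v\|_*,\qquad \sum_\ell\|\pi_\ell\mathcal DF\|_*^2\lesssim\|F\|_W^2. \tag{2.2}$$

**Lemma 4.** Let $M\ge2$ and $M^{-1}\le n\le N\le M$. Suppose $f$ has one mode, and $\hat f$ is supported where $|\xi|$ lies in a subinterval of $[N/2,2N]$ of length $O(n)$. Then, uniformly in the mode,
$$\|e^{-itH}f\|_{L^4_{t,x}}^4\lesssim\frac n{\langle N\rangle}\,(\log M)\,\|f\|_2^4 .$$

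*Proof.* Replacing $\hat f$ by $|\hat f|$ does not decrease the left side. This is the majorant principle: multiply the solution by $e^{-\delta t^2}$, apply Plancherel to its square, and let $\delta\to0$. Since $|\hat f|$ is radial, it suffices to treat
$$v(t,r)=\int J_0(r\rho)e^{-itH(\rho)}a(\rho)\rho^{1/2}d\rho,\qquad\|a\|_2=1 .$$
We have $|J_0(s)|\lesssim\langle s\rangle^{-1/2}$. Cauchy–Schwarz and Plancherel in $t$ give
$$\sup_t|v|^2\lesssim nN\langle Nr\rangle^{-1},\qquad\int|v|^2dt\lesssim N\langle N\rangle^{-1}\langle Nr\rangle^{-1}.$$
So the region $r\le M^5$ contributes $O(n\langle N\rangle^{-1}\log M)$ to $\iint|v|^4r\,dr\,dt$.

For $r>M^5$, use $J_0(s)=\sum_\pm c_\pm s^{-1/2}e^{\pm is}+O(s^{-3/2})$. By the same argument the remainder contributes $O(n/\langle N\rangle)$. The main terms are $r^{-1/2}w(t,\pm r)$, where $w=\int e^{i(r\rho-tH(\rho))}a\,d\rho$.

Plancherel gives $\|w\|_{L^\infty_rL^2_t}\lesssim1$. Since $H''\gtrsim M^{-1}$, van der Corput's lemma and $TT^*$ give $\|w\|_{L^6_{t,r}}\lesssim M^{1/6}$. The region $r\sim R$ therefore contributes at most a constant times
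$$R^{-1}\|w\|_{L^2(|r|\sim R)}\|w\|_{L^6}^3\lesssim(M/R)^{1/2}.$$
The sum over dyadic $R\gtrsim M^5$ is $O(M^{-2})=O(n/\langle N\rangle)$. ∎

Apply the lemma with $n=N\le1$, and use (2.1) at high frequencies. Since $\sigma<1/4$, summation and (V1) give
$$\|v\|_{L^4_{t,x}}\lesssim\|U^\sigma v\|_*\qquad\text{for $v$ of one mode.} \tag{2.3}$$

## 3. Two lemmas on trilinear kernels

For a kernel $K$ on $\mathbb R^3$, define the translation-invariant norm
$$[K]=\sup_{\tau\in\mathbb R}\ \sup_{\|f_j\|_{L^2(\mathbb R)}\le1}\Big|\iint K(x,y,x+y+\tau)f_1(x)f_2(y)f_3(x+y)\,dx\,dy\Big|$$
and the form
$$\mathcal T_K(g)=\int_{\mathbb R}\int_{\mathbb R^3}K(\omega)e^{it(\omega_3-\omega_1-\omega_2)}g_1(t,\omega_1)g_2(t,\omega_2)\overline{g_3(t,\omega_3)}\,d\omega\,dt .$$
Fix $\kappa$ with $\int\kappa=1$ and $\hat\kappa\in C_c^\infty(-1,1)$. Put $\kappa_\Lambda(t)=\Lambda\kappa(\Lambda t)$.

**Lemma 5.** Let $K\in C_c^\infty(\mathbb R^3)$ and $g_j=\kappa_\Lambda*_tg_j^0$, where $g_j^0$ has bounded time support and $\|g_j^0\|_{\mathcal V}\le1$. Then for $0<\theta<1$,
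$$|\mathcal T_K(g)|\lesssim_\theta\langle\Lambda\rangle^\theta[K]^{1-\theta}\big([K]+[\nabla K]\big)^\theta .$$

*Proof.* Take Fourier transforms in time, with dual variables $\tau_j$. The $t$-integral imposes $\omega_3-\omega_1-\omega_2=\tau_3-\tau_1-\tau_2$. Hence
$$|\mathcal T_K(f)|\lesssim[K]\prod_j\|\mathcal F_tf_j\|_{L^1_\tau L^2_\omega}. \tag{3.1}$$

First consider a Schwartz kernel with $\hat K$ supported in $|s|\le R$, where $R\ge2$ is dyadic. Write $\check g(t,y)=\int e^{iy\omega}g(t,\omega)\,d\omega$. At time $t$, the form involves only the values $\check g_j(t,s_j-t)$ with $|s_j|\le R$.

Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{m\in\mathbb Z}\chi(t-m)^3=1$. Let $\Pi_m$ be the projection that restricts $\check g$ to $|y+mR|\le2R$. Then
$$\mathcal T_K(g)=\sum_m\mathcal T_K(f_{1,m},f_{2,m},f_{3,m}),\qquad f_{j,m}=\chi(t/R-m)\Pi_mg_j .$$

Drop the index $j$, and set $c_m=\sup_t\|\Pi_mg(t)\|_2$. For a step function with values $\phi_k$, bounded overlap of the projections gives
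$$\sum_m\sup_k\|\Pi_m\phi_k\|_2^3\lesssim\sum_k\|\phi_k\|_2^3 .$$
By (V1), $\|c\|_{\ell^3}\lesssim1$. Also, (V2) and the time-frequency support of $g$ give
$$\|g(\cdot+h)-g\|_{L^2}\lesssim\min(h^{1/2},h\Lambda^{1/2})\qquad(h>0).$$

Cauchy–Schwarz and Plancherel on dyadic ranges of $\tau$ yield
$$\|\mathcal F_tf_m\|_{L^1L^2}\lesssim R^{-1/2}\|f_m\|_{L^2}+\sum_{h\le R\ \mathrm{dyadic}}h^{-1/2}\|f_m(\cdot+h)-f_m\|_{L^2}.$$
The first term is $O(c_m)$. When the difference falls on the cutoff, the summand is $O((h/R)^{1/2}c_m)$. When it falls on $g$, the summand has $\ell^2_m$ norm $O(\min(1,(h\Lambda)^{1/2}))$.

So the left side has $\ell^3_m$ norm $O(\log(R\langle\Lambda\rangle))$. By (3.1) and Hölder's inequality,
$$|\mathcal T_K(g)|\lesssim[K]\log^3(R\langle\Lambda\rangle).$$

For general $K$, take an inhomogeneous Littlewood–Paley decomposition $K=\sum_{R\ge2}K_R$. Translation invariance gives
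$$[K_R]\lesssim\min\big([K],\,R^{-1}([K]+[\nabla K])\big).$$
Summing in $R$ proves the lemma. ∎

Let $r(\omega)=(\sqrt{1+\omega^2}-1)^{1/2}$ be the inverse function of $H$, and put $r_j=r(\omega_j)$. Use the coordinates $(x,y,\tau)=(\omega_1,\omega_2,\omega_3-\omega_1-\omega_2)$, and set
$$\Gamma_\pm(x,y)=H(|r_1\pm r_2|)-x-y .$$
The $r_j$ are the sides of a nondegenerate triangle exactly when $(x,y)$ belongs to
$$D_\tau=\{x,y>0:\ \Gamma_-<\tau<\Gamma_+\}.$$

For $j=1,2$, let $\alpha_j$ be the angle between the sides $r_j$ and $r_3$. Put $\gamma=\alpha_1+\alpha_2$, so that
$$\cos\gamma=\frac{r_3^2-r_1^2-r_2^2}{2r_1r_2}.$$
The nondegenerate triangles are exhausted by the compact sets
$$\mathcal K_L=\{L^{-1}\le x,y\le L,\quad\Gamma_-+L^{-1}\le\tau\le\Gamma_+-L^{-1}\}.$$

We use three facts about semialgebraic sets [2, Chapter 2].

* They are closed under quantification.
* A positive semialgebraic function of $L$ lies between $L^{-C}$ and $L^C$ for large $L$.
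* In a semialgebraic family of subsets of $\mathbb R$, the number of components is bounded.

The derivatives of the $\alpha_j$ are semialgebraic, because the $\cos\alpha_j$ are. Each derivative is therefore $O(L^C)$ on $\mathcal K_L$.

**Lemma 6.** There are $c,C>0$ such that, if $L\ge2$, $\operatorname{supp}A\subset\mathcal K_L$, $\lambda\ge1$ and $e_1^2+e_2^2=1$, then
$$[Ae^{i\lambda\Phi}]\lesssim L^C\lambda^{-c}\|A\|_{C^1},\qquad\Phi=e_1\alpha_1+e_2\alpha_2 .$$

*Proof.* We may assume that $L$ is large and $\|A\|_{C^1}=1$.

**Step 1: nondegeneracy.** We show that, for each $(\tau,e)$, the function $\partial_x\partial_y(\partial_x-\partial_y)\Phi$ is not identically zero on $D_\tau$.

Put $s=x^{-1/2}$. The functions $sr_1$, $sr_3$ and $r_3^2-r_1^2$ are analytic in $(s,y)$ up to $s=0$, where they equal $1$, $1$ and $y+\tau$. The cosine and sine laws give an analytic expansion
$$\Phi=(e_1-e_2)\alpha_1+e_2\gamma=\frac{\pi e_2}2+s\,q(y)+O(s^2),$$
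$$q(y)=(e_1-e_2)r(y)-e_2\frac{y+\tau-r(y)^2}{2r(y)} .$$
Hence $\partial_x\partial_y(\partial_x-\partial_y)\Phi=\frac12s^3q''(y)+O(s^4)$.

If this vanished identically, $q$ would be affine. But $q=(e_1-e_2)\sqrt y+o(1)$ as $y\to\infty$, so then $e_1=e_2$ and $q\equiv0$. Since $y-r(y)^2$ is not constant, this forces $e_2=0$, a contradiction.

**Step 2: a uniform sublevel bound.** For $\zeta=(x,y,h_1,h_2,h_3)$ and $\nu\in\{0,1\}^3$, put
$$p_\nu=(x+\nu_1h_1+\nu_2h_2,\ y-\nu_1h_1+\nu_3h_3),\qquad
\Theta=\sum_\nu(-1)^{|\nu|+1}\Phi(p_\nu),\qquad\Psi=\partial_{h_1}\Theta .$$

By convexity of $H$, the function $\Gamma_+$ increases and $\Gamma_-$ decreases in each variable. They tend to $\pm\infty$ along the diagonal. Thus $D_\tau$ is preserved by increasing $x$ or $y$, and it contains a quadrant.

It follows that the open set of $\zeta$ with all $p_\nu\in D_\tau$ is connected: translate two such points along $(1,1,0,0,0)$ until all $p_\nu$ lie in the quadrant, then join them by a segment. On this set $\Psi$ is analytic, and
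$$\partial_{h_2}\partial_{h_3}\Psi\big|_{h=0}=\partial_x\partial_y(\partial_x-\partial_y)\Phi .$$
By Step 1, for every $(\tau,e)$, $\Psi$ vanishes identically on no cube.

Let $\mathcal P_L$ be the compact set of $(\zeta,\tau,e)$ for which all $(p_\nu,\tau)\in\mathcal K_L$. Let $m(L)$ be the minimum of $\max_Q|\Psi(\cdot,\tau,e)|$ over all $(\tau,e)$ and all closed axis-parallel cubes $Q$ of side $1/L$ with $Q\times\{(\tau,e)\}\subset\mathcal P_L$. This minimum is positive by compactness, and it is semialgebraic in $L$. So $m(L)\ge L^{-C_0}$ for large $L$.

For $L'\ge L$, the set
$$E_0=\{\zeta:(\zeta,\tau,e)\in\mathcal P_L,\ |\Psi|<(L')^{-C_0}\}\subset[-L,L]^5$$
therefore contains no such cube of side $1/L'$.

For $j=1,\dots,5$, let $E_j$ be the set of $\zeta$ such that the segment of length $1/L'$ from $\zeta$ in the $j$-th coordinate direction lies in $E_{j-1}$. Then $E_5=\emptyset$. Each $E_j$ belongs to a fixed semialgebraic family, so it meets coordinate lines in $O(1)$ intervals. By Fubini, $|E_{j-1}\setminus E_j|\lesssim L^4/L'$. Consequently, uniformly in $(\tau,e)$,
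$$|\{\zeta:(\zeta,\tau,e)\in\mathcal P_L,\ |\Psi|<\eta\}|\lesssim L^6\eta^{1/C_0}. \tag{3.2}$$
For $\eta>L^{-C_0}$ this bound is trivial.

**Step 3: Cauchy–Schwarz.** Fix $\tau$, and let $k(x,y)=Ae^{i\lambda\Phi}$. Let $I$ be the integral in the definition of $[\,\cdot\,]$. Cauchy–Schwarz in $x+y$ gives
$$|I|^2\le\int\Big|\iint k_h(x,y)f_{1,h}(x)f_{2,h}(y)\,dx\,dy\Big|\,dh,$$
where
$$k_h(x,y)=k(x+h,y-h)\overline{k(x,y)},\quad f_{1,h}=f_1(\cdot+h)\bar f_1,\quad f_{2,h}=f_2(\cdot-h)\bar f_2 .$$
The inner integral is at most $1$. It is also at most $\|k_h\|_{\rm op}\|f_{1,h}\|_2\|f_{2,h}\|_2$, where $\|\cdot\|_{\rm op}$ is the norm of the integral operator on $L^2$. Since $\int\|f_{j,h}\|_2^2\,dh\le1$, Chebyshev's inequality gives, for every $\eta>0$,
$$|I|^2\le\eta+\eta^{-4}\mathcal I,\qquad\mathcal I=\int\operatorname{tr}\big((k_hk_h^*)^2\big)dh=\int\tilde A(\zeta)e^{i\lambda\Theta(\zeta)}d\zeta .$$
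Here $\tilde A$ is the product of the eight values $A(p_\nu,\tau)$ or their conjugates.

Split $\mathcal I$ with a smooth cutoff at $|\Psi|\sim\lambda^{-1/4}$. Use (3.2) where $\Psi$ is small, and integrate by parts once in $h_1$ elsewhere. This gives
$$\mathcal I\lesssim L^C\big(\lambda^{-1/(4C_0)}+\lambda^{-1/2}\big).$$
Optimizing in $\eta$ finishes the proof. ∎

## 4. The trilinear estimate

Write $v^+=v$ and $v^-=\bar v$. For dyadic $N_1,N_2,N_3$, set
$$N=\max N_j,\qquad n=\min N_j,\qquad M=\max(2,N,1/n).$$

**Proposition 7.** Let $v_j$ have bounded time support, mode $\ell_j$, and spatial frequencies in $N_j/2\le|\xi|\le2N_j$.

(a) For all signs and all $\varepsilon>0$, uniformly in the modes,
$$\Big|\iint v_1^\pm v_2^\pm v_3^\pm\,dx\,dt\Big|\lesssim_\varepsilon M^\varepsilon\frac{\langle N\rangle^{1/4}}N\prod_j\|v_j\|_* .$$

(b) Fix the $N_j$ and an elementary $\phi$. Suppose one $v_j$ equals $1_{[T,T')}e^{-itH}\phi$, and the other two have $\|\cdot\|_*\le1$. Then the integral tends to $0$ as $T\to\infty$, uniformly in $T'$, in the other two functions, and in their modes.

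*Proof.* We may assume that the two largest $N_j$ are comparable, since otherwise the integral vanishes. In (a), normalize $\|v_j\|_*=1$. With a small absolute constant $c_0$, set
$$\Lambda=c_0\,nNU(N),\qquad v^<=e^{-itH}\big(\kappa_\Lambda*(e^{itH}v)\big),\qquad v^>=v-v^< .$$
Then $\|v_j^<\|_*\lesssim1$, and (V2) gives $\|v_j^>\|_{L^2_{t,x}}\lesssim\Lambda^{-1/2}$. Suppressing the signs, write
$$v_1v_2v_3=v_1^>v_2v_3+v_1^<v_2^>v_3+v_1^<v_2^<v_3^>+v_1^<v_2^<v_3^< . \tag{4.1}$$

**The first three terms.** Decompose the two factors of highest frequency by sharp projections $P_J$ to $|\xi|\in J$, where the intervals $J$ have length $n$. There are $O(M^2)$ intervals, and each interacts with $O(1)$ others.

For $2<p\le4$ we have $\sum_J\|P_Jf\|_2^p\le\|f\|_2^p$. Hence Lemma 4 and (V1) give, for either of these two factors $v$,
$$\Big(\sum_J\|P_Jv\|_{L^4}^p\Big)^{1/p}\lesssim_p\Big(\frac{n\log M}{\langle N\rangle}\Big)^{1/4}.$$
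Taking $p$ close to $2$ bounds the $\ell^2_J$ norm by $M^{\varepsilon/2}(n/\langle N\rangle)^{1/4}$. The factor of lowest frequency has $L^4$ norm $O(M^{\varepsilon/2}n^{1/4})$.

Put the factor $v_j^>$ in $L^2$ and the other two in $L^4$. By Cauchy–Schwarz in $J$, each of the three terms is at most a constant times
$$M^\varepsilon\Lambda^{-1/2}n^{1/2}\langle N\rangle^{-1/4}\sim M^\varepsilon\langle N\rangle^{1/4}/N .$$

**The last term.** If all three signs agree, it vanishes, because $\sum_jH(\xi_j)>3\Lambda$. Otherwise we may relabel and conjugate so that it is $\iint v_1^<v_2^<\overline{v_3^<}$. This vanishes unless $\ell_3=\ell_1+\ell_2$. Only frequencies with $|\tau|\le3\Lambda$ contribute, where $\tau=H(r_3)-H(r_1)-H(r_2)$ and $r_j=|\xi_j|$.

Suppose $r_j\sim N_j$ and $|\tau|\le4\Lambda$. Since $\max(r_1,r_2)\sim N$,
$$\Gamma_+=\int_0^{r_1}\!\!\int_0^{r_2}H''(s+s')\,ds\,ds'\sim r_1r_2U(N),\qquad-\Gamma_-\gtrsim\frac{r_1r_2}{U(N)} .$$
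For small $c_0$ we thus have $|\tau|\le\frac12\min(\Gamma_+,-\Gamma_-)$. In particular $H(r_3)\ge\frac12(H(r_1)+H(r_2))$. So $r_3\sim N$ and $\min(r_1,r_2)\sim n$, and the point lies in $\mathcal K_{CM^3}$.

For $r>r'\ge0$ we have $r^2-r'^2\sim U(r)(H(r)-H(r'))$. The cosine law then gives
$$1-\cos\gamma\sim\frac{U(N)(\Gamma_+-\tau)}{r_1r_2}\gtrsim U(N)^2,\qquad
1+\cos\gamma\sim\frac{U(N)(\tau-\Gamma_-)}{r_1r_2}\gtrsim1 .$$
Hence $\sin\gamma\gtrsim U(N)$.

In polar frequency coordinates, write
$$\widehat{v_j^<}(t,\xi)=e^{-itH(r)}e^{i\ell_j\theta}\big(H'(r)/r\big)^{1/2}g_j(t,H(r)).$$
Up to a constant this is an $L^2$ isometry, so the $g_j$ are as in Lemma 5.

For fixed $\xi_3$, the map $\xi_1\mapsto(|\xi_1|,|\xi_3-\xi_1|)$ is two-to-one with Jacobian $\sin\gamma$. At the two preimages, the polar angles of $\xi_1$ and $\xi_2=\xi_3-\xi_1$ are $\theta_3\pm\alpha_1$ and $\theta_3\mp\alpha_2$. So the last term is a constant times $\mathcal T_K(g)$, where
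$$K=\beta\,\frac{r_3\cos(\ell_1\alpha_1-\ell_2\alpha_2)}{\sin\gamma\,\prod_{j=1}^3\big(r_jH'(r_j)\big)^{1/2}} .$$
Here $\beta$ is a product of smooth cutoffs to $r_j\sim N_j$ and $|\tau|\le4\Lambda$, equal to $1$ on the contributing region.

We have $|K|\lesssim N^{-1}(n\langle n\rangle)^{-1/2}$. One of $\omega_1,\omega_2$ ranges over an interval of length $O(n\langle n\rangle)$. Young's inequality therefore gives $[K]\lesssim N^{-1}$.

Let $\lambda=\max(1,|(\ell_1,\ell_2)|)$. Lemma 6 gives $[K]\lesssim M^C\lambda^{-c}$, and differentiation gives $[K]+[\nabla K]\lesssim M^C\lambda$. Interpolating the two bounds on $[K]$ gives $[K]\lesssim N^{-1}M^{\varepsilon/2}\lambda^{-c_1}$ for some $c_1=c_1(\varepsilon)>0$. Lemma 5 with sufficiently small $\theta$ now yields
$$|\mathcal T_K(g)|\lesssim_\varepsilon N^{-1}M^\varepsilon\lambda^{-c_1/2}. \tag{4.2}$$
This proves (a).

**Proof of (b).** Place the distinguished factor $v$ first in (4.1). Then $v^<=\vartheta(t)e^{-itH}\phi$, where, with constants depending on $\Lambda$,
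$$|\vartheta|\lesssim\langle(T-t)_+\rangle^{-2},\qquad|\vartheta-1_{[T,T')}|\lesssim\langle t-T\rangle^{-2}+\langle t-T'\rangle^{-2}.$$
By (2.1), both $\|v^>\|_{L^1_tL^\infty_x}$ and $\|v^<\|_{L^4_{t,x}}$ tend to $0$. This handles the first three terms of (4.1).

By (4.2), the last term is uniformly small when $\lambda$ is large. Bounded $\lambda$ leaves finitely many kernels $K$. For each of them, integrate by parts twice in the $\omega$ variable belonging to $\phi$. This bounds the term by $C\int|\vartheta(t)|\langle t\rangle^{-2}dt$, which tends to $0$. ∎

## 5. The nonlinear estimates

### The normal form

Following [7], set
$$\mathcal N_2(u)=-2iu_R^2-4H^{-1}\nabla\cdot(u_R\nabla u_I),\qquad
\mathcal N_3(u)=-i|u|^2u_R+U(|u|^2u_I).$$
Both map $\mathcal E$ continuously into $L^2$.

**Lemma 8.** Let $u\in C(I;\mathcal E)$, with $\sup_t\|u\|_3$ small and $z=Z(u)\in C(I;\mathcal H)$. Then $1+u$ solves (GP) if and only if
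$$\partial_tz=-iHz+\mathcal N_2(u)+\mathcal N_3(u). \tag{5.1}$$

*Proof.* The function $1+u$ is continuous in the energy space. With $q=2u_R+|u|^2$, the equation (GP) reads
$$\partial_tu=F:=i\big(\Delta u-q(1+u)\big)\in C(I;H^{-1}).$$
Put $w=Vz=u+G|u|^2$ and $G_uh=2G\operatorname{Re}(\bar uh)$. We have
$$F_R=-\Delta u_I+qu_I,\qquad F_I=-(2-\Delta)w_R-qu_R,$$
$$\operatorname{Re}\big((1+\bar u)F\big)=-\Delta u_I-\nabla\cdot(u_R\nabla u_I-u_I\nabla u_R).$$
These identities give $(1+G_u)F=V(-iHz+\mathcal N_2+\mathcal N_3)$.

Multiplication by $u\in\mathcal E$ maps $H^2$ to $H^1$, so $G_u$ maps $H^{-1}$ to $L^2$. Its norm on $L^2$ is $O(\|u\|_3)$. Hence $1+G_u$ is invertible on $H^{-1}$, continuously in $u$. Finally,
$$w(t')-w(t)=\big(1+G_{(u(t)+u(t'))/2}\big)\big(u(t')-u(t)\big).$$
Thus $\partial_tu=F$ if and only if $\partial_tw=(1+G_u)F$. ∎

### Quadratic terms

Let $Q$ be the symmetric real-bilinear map with $Q(z,z)=\mathcal N_2(Vz)$. It is bounded from $\dot H^1\times\dot H^1$ to $L^2$. Set $\mathcal B(z,w)=\mathcal DQ(z,w)$.

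**Proposition 9.** For $\mathcal Z=X$ or $Y$, uniformly in the time interval,
$$\|\mathcal B(z,w)\|_{\mathcal Z}\lesssim\|z\|_X\|w\|_{\mathcal Z}. \tag{5.2}$$
For each $\varphi\in\mathcal H$ there are numbers $\epsilon_T\to0$ such that, on $[T,\infty)$,
$$\|\mathcal B(e^{-itH}\varphi,w)\|_{\mathcal Z}\le\epsilon_T\|w\|_{\mathcal Z}. \tag{5.3}$$

*Proof.* Use $\nabla\cdot(f\nabla g)=\frac12\sum_\pm\partial_\mp(f\partial_\pm g)$. Then $Q$ is a finite sum of terms $A_3[(A_1z)^\pm(A_2w)^\pm]$, where each multiplier $A_j$ maps single modes to single modes. Each term takes input modes $\ell_1,\ell_2$ to one mode $\ell_3=\pm\ell_1\pm\ell_2$.

At input frequencies $N_1,N_2$ and output frequency $N_3$, the product of the symbols is $O(U(N_1)U(N_2)\langle N\rangle/\langle N_3\rangle)$. Since the two largest frequencies are comparable,
$$U(N_3)^\sigma\big(U(N_1)U(N_2)\big)^{1-\sigma}U(N)^{-1}\lesssim U(n)^\sigma .$$
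By (V4) and Proposition 7(a), the norm $\|U^\sigma\cdot\|_*$ of the corresponding piece of $\mathcal B$ is at most a constant times
$$M^\varepsilon U(n)^\sigma\frac{\langle N\rangle^{1/4}}{\langle N_3\rangle}\,\|U^\sigma P_{N_1}\pi_{\ell_1}z\|_*\,\|U^\sigma P_{N_2}\pi_{\ell_2}w\|_* . \tag{5.4}$$
Cauchy–Schwarz gives
$$\sum_\ell\|U^\sigma P_{N_1}\pi_\ell z\|_*\lesssim\Big(\sum_\ell(\langle N_1\rangle+|\ell|)^{-2}\Big)^{1/2}\|z\|_X\lesssim\langle N_1\rangle^{-1/2}\|z\|_X .$$

We sum the modes using $\ell^1*\ell^2\subset\ell^2$.

* For the output weight $\langle N_3\rangle$, put $z$ in $\ell^1$ and $w$ in $Y$. Use $\langle N_1\rangle^{-1/2}\langle N_2\rangle^{-1}\lesssim\langle N\rangle^{-1/2}$.
* For the output weight $|\ell_3|\le|\ell_1|+|\ell_2|$, symmetry reduces us to $|\ell_2|$. Put $z$ in $\ell^1$ and $w$ in $X$. Use $\langle N_1\rangle^{-1/2}\langle N_3\rangle^{-1}\lesssim\langle N\rangle^{-1/2}$.

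In both cases the resulting constant is
$$M^\varepsilon U(n)^\sigma\langle N\rangle^{-1/4}\lesssim M^{\varepsilon-\sigma}.$$
For $\varepsilon=\sigma/2$ this is summable over all dyadic triples, which proves (5.2).

By (5.2) and density, it suffices to prove (5.3) for elementary $\varphi$. By Proposition 7(b), the constant for each dyadic triple then tends to $0$, uniformly in the modes. Dominated convergence finishes the proof. ∎

### Higher-order terms

Define
$$\|u\|_{S^p}^2=\sum_\ell\big(\langle\ell\rangle\|\pi_\ell u\|_{L^p_{t,x}}+\|\nabla\pi_\ell u\|_{L^p_{t,x}}\big)^2,\qquad
\|u\|_S=\|u\|_{S^4}+\sum_\ell\|\pi_\ell u\|_{L^\infty_tL^3_x}.$$
We take $S$ to be a subspace of $C(I;L^3)$.

We have $\|\pi_\ell f\|_3\lesssim\|\pi_\ell f\|_{\dot H^{1/3}}\lesssim\langle\ell\rangle^{-2/3}\|\pi_\ell f\|_{\mathcal H}$. With (2.2) and (2.3), this gives the first statement in
$$\|Vz\|_S\lesssim\|z\|_X,\qquad\lim_{T\to\infty}\|Ve^{-itH}\varphi\|_{S([T,\infty))}=0\quad(\varphi\in\mathcal H). \tag{5.5}$$
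The second follows from the first, density and (2.1).

The Leibniz rule, Hölder's inequality and $\ell^1*\ell^2\subset\ell^2$ give
$$\|uv\|_{S^2}\lesssim\|u\|_{S^4}\|v\|_{S^4},\quad
\|uv\|_{S^{4/3}}\lesssim\|u\|_{S^2}\|v\|_{S^4},\quad
\|G(uv)\|_S\lesssim\|u\|_S\|v\|_S. \tag{5.6}$$
For the last bound, the kernel of $G$ lies in $L^{3/2}$, so $G$ maps $L^{12/7}$ to $L^4$ and $L^{3/2}$ to $L^3$. In the $S^4$ norm, put the factor carrying the derivative or the weight in $L^4_{t,x}$, and the other factor in $L^\infty_tL^3_x$.

Let $z\in X$ satisfy $\|Vz\|_S\le\eta$, with $\eta$ small. By (5.6), the equation
$$u=Vz-b,\qquad b=G|u|^2,$$
has a unique solution with $\|u\|_S\le2\eta$, and this solution is Lipschitz in $Vz\in S$. At each time, $u(t)$ is also the unique small solution in $L^3$, and $\|u(t)\|_3\le2\|Vz(t)\|_3$. Since $b\in C(I;W^{2,3/2})\subset C(I;H^1)$, we have $u\in C(I;\mathcal E)$.

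Define $\mathcal C(z)=\mathcal D\mathcal R$, where
$$\mathcal R=\mathcal N_2(u)+\mathcal N_3(u)-Q(z,z)=2ib(2u_R+b)+4H^{-1}\nabla\cdot(b\nabla u_I)+\mathcal N_3(u). \tag{5.7}$$
Note that
$$H^{-1}\nabla\cdot(b\nabla u_I)=-U(bu_I)-H^{-1}\nabla\cdot(u_I\nabla b).$$
So $\mathcal R$ is a finite sum of terms $A[(A'|u|^2)v]$ with $v\in\{u,\bar u,b\}$. Here $A$ and $A'$ are $L^2$-bounded Fourier multipliers that shift modes by at most one.

By (2.2), $\|\mathcal DAF\|_X\lesssim\|F\|_{S^{4/3}}$. Thus, if $\|Vz\|_S,\|Vz'\|_S\le\eta$, (5.6) gives
$$\|\mathcal C(z)\|_X\lesssim\eta^3,\qquad\|\mathcal C(z)-\mathcal C(z')\|_X\lesssim\eta^2\|z-z'\|_X. \tag{5.8}$$

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Let $z^0=e^{-itH}\varphi$, $I=[T,\infty)$ and $t_0=\infty$. For $z=z^0+y$, we solve
$$y=\mathcal B(z^0,z^0)+2\mathcal B(z^0,y)+\mathcal B(y,y)+\mathcal C(z^0+y). \tag{6.1}$$

Consider the ball $\|y\|_X\le\eta$. By (5.5), $\|Vz\|_S\lesssim\eta$ on this ball when $T$ is large. By Proposition 9 and (5.8), the right side of (6.1) has norm at most $o(1)+C\eta^2$ and Lipschitz constant at most $o(1)+C\eta$, as $T\to\infty$. It is therefore a contraction if we choose first $\eta$ small and then $T$ large.

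By Lemma 8, the fixed point gives a solution of (GP) on $I$. It extends globally by [4]. Applying (V3) to each mode, and then dominated convergence, gives $\|y\|_{X([T',\infty))}\to0$ as $T'\to\infty$. By (5.5), $\|u(t)\|_3\to0$. So the solution scatters to $\varphi$.

Conversely, suppose $1+\tilde u$ scatters to $\varphi$, and put $\tilde y=Z(\tilde u)-z^0$. Again (V3) gives $\|\tilde y\|_{X([T',\infty))}\to0$. For large times, $\tilde u$ is the small $L^3$ solution of $\tilde u=VZ(\tilde u)-G|\tilde u|^2$. By Lemma 8, $\tilde y$ solves (6.1) in the contraction ball on $[T',\infty)$ for large $T'$. The two solutions agree there, and hence everywhere by [4]. ∎

**Proof of Theorem 2.** Take $I=\mathbb R$ and $t_0=0$. For $\|z_0\|_{\mathcal H}\le\delta$, the equation
$$z=e^{-itH}z_0+\mathcal B(z,z)+\mathcal C(z)$$
is a contraction on a ball of radius $C\delta$ in $X(\mathbb R)$, by (5.2), (5.5) and (5.8). Lemma 8 gives a solution $1+u$. If $z_0=Z(u_0)$, then $u(0)=u_0$, by uniqueness of small solutions in $L^3$.

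By (V3), $e^{itH}z(t)$ has limits $\varphi_\pm$ in $\mathcal H$. As above, $\|u(t)\|_3\to0$. The map $z_0\mapsto\varphi_\pm-z_0$ vanishes at $0$ and has Lipschitz constant $O(\delta)$. This gives the bi-Lipschitz assertion.

Finally, since $\sigma>0$,
$$\|U^{\sigma-1}f\|_2\lesssim\|f\|_1+\|f\|_2,\quad
\|U^{\sigma-1}Gf\|_2\lesssim\|f\|_1,\quad
\|\nabla U^{\sigma-1}f\|_2\lesssim\|f\|_{H^1}.$$
Also $\|\Omega|u_0|^2\|_1\le2\|u_0\|_2\|\Omega u_0\|_2$. So smallness of (1.2) implies the hypothesis. ∎

## 7. Proof of Theorem 3

Let $a=\mathcal B(z^0,z^0)$, with $t_0=\infty$. We quote one estimate from [7, Lemma 4.1 and Section 4.1], where $a$ is called $Asy(u^0)$. Under (1.1), with no smallness assumption,
$$\|a(t)\|_{\dot H^\theta}\lesssim t^{-\theta}(\log t)^2\qquad(0<\theta\le1,\ t>2). \tag{7.1}$$
This estimate is used only in this section.

From (1.1) we obtain $\|P_N\varphi\|_2\lesssim\min(N,N^{-1})$ and
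$$\|P_N\varphi\|_1\lesssim\|P_N\varphi\|_2^{1/2}\,\||x|^2P_N\varphi\|_2^{1/2}\lesssim\langle N\rangle^{-5/4}.$$
Put $d(f)=|Uf|+|\nabla Uf|+|\nabla f|$, and fix a small $\varepsilon>0$. By (2.1), (7.1) and Sobolev embedding,
$$\|d(z^0)\|_\infty\lesssim t^{-1},\qquad\|d(a)\|_2\lesssim t^{-1+\varepsilon},\qquad\|V(z^0+a)\|_4\lesssim t^{-1/2+\varepsilon}.$$

All space-time norms below are on $[T,\infty)$. Set
$$v=z-z^0-a,\qquad E=\|v\|_Y,\qquad\mu=\|u\|_{L^4_{t,x}}.$$
We know that $\|a\|_X$, $\|v\|_X$ and $\mu$ tend to $0$ as $T\to\infty$. Moreover,
$$v=\mathcal B(2z^0+a,a)+\mathcal B(2z^0+2a+v,v)+\mathcal C(z). \tag{7.2}$$
By Proposition 9, the middle term has $Y$ norm $o(1)E$.

For the other two terms we use the following consequence of (2.2):
$$\|\mathcal D(F_1+UF_2+H^{-1}\nabla\cdot F_3)\|_Y\lesssim\big\||F_1|+|\nabla F_1|+|\nabla F_2|+|F_3|\big\|_W. \tag{7.3}$$
It bounds the first term of (7.2) by
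$$\|d(z^0)d(a)\|_{L^1L^2}+\||Ua|\,d(a)\|_{L^{4/3}}\lesssim T^{-1+2\varepsilon}.$$

Since $\|b\|_4\lesssim\|u\|_3\|u\|_4$, we have $\|u(t)\|_4\lesssim\|Vz(t)\|_4$. By (2.3) and $\ell^1*\ell^2\subset\ell^2$, we also have $\|(Vv)^2\|_{L^2_{t,x}}\lesssim\|v\|_XE$. Hence
$$\sup_{t\ge T}\|u(t)\|_4\lesssim T^{-1/2+\varepsilon}+E,\qquad\mu^2\lesssim T^{-1/2+2\varepsilon}+E. \tag{7.4}$$

Let $\tilde b=|b|+|\nabla b|$ and $\rho=|u|^2+\tilde b$. By (5.7) and (7.3),
$$\|\mathcal C(z)\|_Y\lesssim\big\|\rho\,\big(d(z^0)+d(a)+d(v)+\tilde b\big)\big\|_W .$$
We have $\|\tilde b\|_2+\|\tilde b\|_4\lesssim\|u\|_4^2$. Together with (2.2) and (7.4), this gives $\|\nabla u\|_{L^4_{t,x}}\lesssim1$ and
$$\|\rho\|_{L^2_{t,x}}\lesssim\mu^2,\qquad
\|\rho\|_{L^2L^4}\lesssim\||u|^2\|_{L^2H^1}\lesssim\mu,\qquad
\|d(v)+\tilde b\|_{L^4_{t,x}}\lesssim E+T^{-1/2+\varepsilon}.$$
Put $\rho\,d(z^0)$ in $L^1L^2$ and the remaining products in $L^{4/3}$, using $d(a)\in L^4L^2$. This gives
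$$\|\mathcal C(z)\|_Y\lesssim\mu^2T^{-1/2+\varepsilon}+\mu T^{-3/4+\varepsilon}+\mu^2E .$$

Now $\mu T^{-3/4}\le\mu^2T^{-1/2}+T^{-1}$. So (7.2) and (7.4) yield $E\lesssim T^{-1+3\varepsilon}+o(1)E$, and therefore $E\lesssim T^{-1+3\varepsilon}$ for large $T$.

With (7.1) and (7.4), this proves the theorem for $\sigma\le\theta\le1$. The function $\varphi$ lies in $\mathcal H$ for every $\sigma\in(0,1/4)$. The spaces are nested, so uniqueness shows that the solution does not depend on $\sigma$. This covers all $0<\theta\le1$. ∎

## References

1. F. Béthuel, P. Gravejat, J.-C. Saut, *Travelling waves for the Gross–Pitaevskii equation II*, Comm. Math. Phys. 285 (2009).
2. J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
3. M. Christ, X. Li, T. Tao, C. Thiele, *On multilinear oscillatory integrals, nonsingular and singular*, Duke Math. J. 130 (2005).
4. P. Gérard, *The Cauchy problem for the Gross–Pitaevskii equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006).
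5. Z. Guo, Z. Hani, K. Nakanishi, *Scattering for the 3D Gross–Pitaevskii equation*, Comm. Math. Phys. 359 (2018); arXiv:1611.08320.
6. S. Gustafson, K. Nakanishi, T.-P. Tsai, *Scattering for the Gross–Pitaevskii equation*, Math. Res. Lett. 13 (2006), 273–285.
7. S. Gustafson, K. Nakanishi, T.-P. Tsai, *Global dispersive solutions for the Gross–Pitaevskii equation in two and three dimensions*, Ann. Henri Poincaré 8 (2007), 1303–1331; arXiv:math/0605655. Numbering follows the arXiv version. A correction appears in the appendix of [8].
8. S. Gustafson, K. Nakanishi, T.-P. Tsai, *Scattering theory for the Gross–Pitaevskii equation in three dimensions*, Commun. Contemp. Math. 11 (2009), 657–707.
9. M. Hadac, S. Herr, H. Koch, *Well-posedness and scattering for the KP-II equation in a critical space*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).
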